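\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\gg{\mathfrak{g}}
\def\kk{\mathfrak{k}}
\def\mm{\mathfrak{m}}
\def\lll{\mathfrak{l}}
\def\RR{\mathbb{R}}
\def\bric{\overline{\operatorname{ric}}}
\def\II{\mathrm{I\!I}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
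\DeclareMathOperator{\SU}{SU}

\title{On the Isometry Group of Immortal Einstein Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a spatially compact, globally hyperbolic vacuum spacetime with a non-abelian, compact, connected group of isometries has finite volume and finite lifetime. The dimension and the codimension of the orbits are arbitrary. We also prove that spatially homogeneous vacuum solutions recollapse on every compact homogeneous space other than a torus.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical ways of evolving a Riemannian metric by its Ricci curvature. One is the Ricci flow $\partial_t g=-2\ric(g)$. The other is the vacuum Einstein equation
\begin{equation}\label{eq:vacuum}
\bric(\bar g)=0,\qquad \bar g=-N^2dt^2+g(t),
\end{equation}
which is of second order in $g(t)$. Borrowing the terminology of \cite{AM11,Lot18}, we call a globally hyperbolic solution $(M^{n+1},\bar g)$ of \eqref{eq:vacuum} an \textit{Einstein flow}. Its \textit{lifetime} is the supremum of the lengths of its timelike curves, and it is \textit{immortal} if the lifetime is infinite. A metric with $\ric(g)=-(n-1)g$ generates immortal solutions of both equations, namely $(1+2(n-1)t)g$ and $-dt^2+t^2g$.

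For the Ricci flow, compact semisimple symmetry obstructs immortality. B\"ohm \cite{Boe15} proved finite extinction on all compact homogeneous spaces other than tori. Araujo \cite{Ara23} extended this to all almost-effective homogeneous spaces $G/H$ such that $G$ has a non-trivial compact, connected, semisimple normal subgroup. These results support the dynamical Alekseevskii conjecture of B\"ohm and Lafuente \cite{BL18}, which predicts that immortal homogeneous Ricci flows occur only on spaces covered by $\RR^n$. Its static case is the Alekseevskii conjecture, proved in \cite{BL23}; for further cases see \cite{Ara24,Ara25,Bil25}.

For the Einstein flow, the question of which geometries are doomed is older. The \textit{closed universe recollapse conjecture} \cite{BGT86} predicts that a spacetime with ordinary matter and with Cauchy hypersurface $\mathbb S^3$ or $\mathbb S^2\times\mathbb S^1$ cannot expand forever. One standard form of the conjecture asserts that the lifetime is finite. Lin and Wald \cite{LW89,LW90} proved recollapse for left-invariant data on $\SU(2)$, and Burnett \cite{Bur95} proved that spherically symmetric closed universes have finite lifetime. These results concern dimension $3+1$, where the symmetry reduces \eqref{eq:vacuum} to an explicit ordinary differential equation or to a system in one space variable. To our knowledge, no such theorem was available in higher dimensions even for general compact homogeneous spaces.

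In higher dimensions it is not enough to assume that the Cauchy hypersurface admits positive scalar curvature, since there are closed manifolds carrying Einstein metrics of both signs \cite{CL97}. By Lawson and Yau \cite{LY74}, a natural stronger hypothesis is the presence of a non-abelian compact symmetry group. We show that this hypothesis alone suffices.

\begin{maintheorem}
Let $(M,\bar g)$ be an Einstein flow of any dimension with compact Cauchy hypersurfaces. Assume that either
\begin{enumerate}
\item a non-abelian, compact, connected Lie group acts effectively and isometrically on $M$, or
\item the identity component of the isometry group of the universal cover of $M$ has a non-trivial compact, connected, semisimple normal subgroup.
\end{enumerate}
Then $M$ has finite volume and finite lifetime.
\end{maintheorem}

Thus every timelike geodesic is incomplete in both directions, and every compact, connected group of isometries of a spatially compact, immortal Einstein flow is a torus. Case (2) is Araujo's restriction on the isometry group, now for the Einstein equation and without homogeneity. The orbits may have any codimension, may have several types, and may include fixed points. We also allow matter, subject to the energy condition \eqref{eq:energy} below. In dimension $3+1$ this gives one proof of finite lifetime for both the Bianchi~IX and the spherically symmetric spacetimes with non-negative energy and pressures.

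The volume bound is explicit. Let $K$ be the semisimple part of the group in (1), or the subgroup in (2) taken maximal. Let $X_1,\dots,X_r$ be the Killing fields of a basis of its Lie algebra which is orthonormal for minus the Killing form, and put $a^2=\sum_\alpha|X_\alpha|^2$. If $\Sigma$ is an invariant spacelike Cauchy hypersurface, with unit normal $\nu$ and mean curvature $\theta$, then
\begin{equation}\label{eq:volume}
\vol(M)\le 2\sqrt\pi\int_\Sigma a\,\exp\big((a\theta+\nu(a))^2\big)\,d\Sigma .
\end{equation}

None of the hypotheses can simply be dropped. Kasner spacetimes over tori are immortal and have abelian symmetry. Minkowski space is immortal and $\SO(n)$-invariant, but not spatially compact. The cone over a closed hyperbolic manifold is immortal, and its universal cover is $\SO(n)$-invariant, but this subgroup is not normal.

In the homogeneous case we obtain recollapse in the strongest sense, and compactness is not needed. Under the hypothesis of \cite{Ara23}, and in particular on every compact homogeneous space other than a torus, the volume density of each homogeneous Einstein flow rises from zero to a unique maximum and returns to zero in finite time (Theorem \ref{theo:homogeneous}). This settles the analogue of the dynamical Alekseevskii conjecture for the Einstein flow when $G$ is compact or $n\le4$ (Corollary \ref{cor:alek}). We do not prove that analogue for all homogeneous spaces.

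The arguments of \cite{Boe15,Ara23} follow the largest eigenvalue of the metric, in whose direction the Ricci curvature is positive. This does not carry over to \eqref{eq:vacuum}. There is no maximum principle, and the second time derivative of the size of the orbits contains a kinetic term of the wrong sign. Our main observation is that the Raychaudhuri equation absorbs this term, provided that it is applied along the geodesics of the conformal metric $a^2\bar g$. The quantity $a\theta+\nu(a)$ then decreases at a definite rate. This gives no direct bound on the length of these geodesics, but it forces the volume element along them to decay like a Gaussian. Finite lifetime is then deduced from finite volume.

Several ingredients have well-known precedents. Our curvature estimate is a traced version of the algebraic Bochner theorems of \cite{Boe15,Ara23}. For one Killing field in dimension $3+1$, the factor $a^2$ is that of Geroch's reduction \cite{Ger71}, and conformal geodesics were used to prove diameter bounds by Shen and Ye \cite{SY96}. The volume comparison is of Heintze--Karcher type, as in \cite{TG13}. The last step is a Lorentzian form of the linear volume growth argument of Calabi and Yau \cite{Yau76}.

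Section 2 contains the curvature estimate, which is purely Riemannian. In Section 3 we prove the monotonicity formula and two volume estimates, from which the main theorem follows. We close that section with homogeneous flows and with the situation in low dimensions.

\section{A uniform lower bound for the curvature of the orbits}

Throughout, $K$ is a non-trivial compact, connected, semisimple Lie group with Lie algebra $\kk$ and Killing form $B$. We put $\langle\cdot,\cdot\rangle=-B$. When $K$ acts isometrically on a manifold, we identify elements of $\kk$ with Killing fields, choose a $\langle\cdot,\cdot\rangle$-orthonormal basis $\{X_\alpha\}$ of $\kk$, and set
\[
a^2\coloneqq\sum_\alpha|X_\alpha|^2 .
\]
This function does not depend on the basis. Since automorphisms of $\kk$ preserve $B$, it is invariant under every isometry that normalizes the action of $K$. If the orbits are Riemannian, then $a$ vanishes exactly at the fixed points.

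In any signature, a Killing field $X$ has skew-symmetric derivative and satisfies Bochner's formula
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|X|^2=|\nabla X|^2-\ric(X,X).
\end{equation}

\begin{proposition}\label{prop:bochner}
Let $K$ act isometrically on a Riemannian manifold $(U,g)$. At every point which is not fixed by $K$,
\[
\sum_\alpha|\nabla X_\alpha|^2\ \ge\ 2|\nabla a|^2+\frac12 .
\]
\end{proposition}

\begin{proof}
Let $O=K/H$ be the orbit of such a point and let $d\ge1$ be its dimension. Denote its Levi-Civita connection by $\nabla^O$ and its second fundamental form by $\II$. For $X\in\kk$, the tangential block of the skew-symmetric tensor $\nabla X$ is $\nabla^OX$, and the two mixed blocks are given by $\II(X,\cdot)$. Therefore
\[
|\nabla X|^2\ge|\nabla^OX|^2+2|\II(X,\cdot)|^2 .
\]
The gradient of $\frac12|X|^2$ is $-\nabla_XX$, and $\nabla a$ is normal to $O$. Hence $a\nabla a=-\sum_\alpha\II(X_\alpha,X_\alpha)$, and the Cauchy--Schwarz inequality gives $|\nabla a|^2\le\sum_\alpha|\II(X_\alpha,\cdot)|^2$. Since $a$ is constant on $O$, formula \eqref{eq:bochner} on $O$ now yields
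\begin{equation}\label{eq:reduction}
\sum_\alpha|\nabla X_\alpha|^2-2|\nabla a|^2\ \ge\ \sum_\alpha|\nabla^OX_\alpha|^2=\sum_\alpha\ric_O(X_\alpha,X_\alpha).
\end{equation}

Let $\mm$ be the $\langle\cdot,\cdot\rangle$-orthogonal complement of the isotropy algebra in $\kk$. Choose a $\langle\cdot,\cdot\rangle$-orthonormal basis $e_1,\dots,e_d$ of $\mm$ with $g(e_i,e_j)=x_i\delta_{ij}$ at the given point. The right-hand side of \eqref{eq:reduction} equals $\sum_i\ric_O(e_i,e_i)$. The numbers $c_{ijk}=\langle[e_i,e_j],e_k\rangle$ are totally skew-symmetric, and the Ricci formula for homogeneous spaces \cite[Corollary 7.38]{Bes87} reads
\[
\ric_O(e_i,e_i)=\frac12-\frac12\sum_{j,k}c_{ijk}^2\frac{x_k}{x_j}+\frac14\sum_{j,k}c_{ijk}^2\frac{x_i^2}{x_jx_k}.
\]
Summing over $i$ and symmetrizing in the three indices, we get
\[
\sum_i\ric_O(e_i,e_i)=\frac d2+\frac1{12}\sum_{i,j,k}c_{ijk}^2\,\frac{F(x_i,x_j,x_k)}{x_ix_jx_k},
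\]
where
\[
F(x,y,z)=x^3+y^3+z^3-x^2(y+z)-y^2(x+z)-z^2(x+y).
\]
Schur's inequality states that $F(x,y,z)\ge-3xyz$ for positive $x,y,z$. Moreover,
\[
\sum_{j,k}c_{ijk}^2\le|\ad e_i|^2=-B(e_i,e_i)=1 .
\]
It follows that $\sum_i\ric_O(e_i,e_i)\ge\frac d2-\frac d4=\frac d4$. In particular $O$ is not flat, so $d\ge2$, and the claim follows from \eqref{eq:reduction}.
\end{proof}

\begin{remark}
Along a $K$-invariant Ricci flow, \eqref{eq:bochner} and Proposition \ref{prop:bochner} give $(\partial_t-\Delta)a^2\le-1$. When $K$ is normal in a transitive group, $a$ is constant in space, and this recovers the theorem of \cite{Ara23}. The gradient term in Proposition \ref{prop:bochner} plays no role there. For the Einstein flow we will need it, with its exact coefficient.
\end{remark}

\section{Einstein Flow with Symmetry}

Spacetimes are smooth, connected and time-oriented, of signature $(-,+,\dots,+)$ and dimension $n+1$. Bars refer to the spacetime metric, and $\Box$ and $\dv$ are its wave operator and divergence. For a spacelike hypersurface with future unit normal $\nu$, we write $S=\bar\nabla\nu$ for the shape operator and $\theta=\tr S$ for the mean curvature.

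A \textit{semisimple symmetry} of a spacetime $M$ consists of a normal covering $\tilde M\to M$, possibly trivial, and a group $K$ as in Section 2 which is a subgroup of the isometry group of $\tilde M$ normalized by the deck transformations. The function $\sum_\alpha|X_\alpha|^2$ then descends to $M$. We call a function on $M$, or a subset of $M$, \textit{invariant} if its lift is $K$-invariant.

In place of \eqref{eq:vacuum} we only assume the energy condition
\begin{equation}\label{eq:energy}
\begin{aligned}
&\bric(\nu,\nu)\ge0 &&\text{for all timelike vectors }\nu,\\
&\bric(\nu,\nu)\ge\bric(e,e) &&\text{for all unit $e$ tangent, and unit timelike $\nu$ normal, to a $K$-orbit.}
\end{aligned}
\end{equation}
It holds whenever $\bric=\lambda\bar g$ with $\lambda\le0$. In dimension $3+1$, suppose that $\bric-\frac12\overline{\scal}\,\bar g$ has diagonal entries $\rho,p_1,p_2,p_3$ in an orthonormal frame $\nu,e,e_2,e_3$. Then
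\[
\bric(\nu,\nu)=\tfrac12(\rho+p_1+p_2+p_3),\qquad \bric(\nu,\nu)-\bric(e,e)=p_2+p_3 .
\]
So \eqref{eq:energy} holds if energy and pressures are non-negative in every frame. It also holds for Maxwell fields, for which $p_2+p_3=\rho-p_1\ge0$.

We first recall that invariant Cauchy hypersurfaces exist; compare \cite{Mul16}.

\begin{lemma}\label{lemma:time}
A globally hyperbolic spacetime with a semisimple symmetry has a smooth invariant function $t$ whose gradient is timelike and whose level sets are Cauchy hypersurfaces. In particular, the $K$-orbits are spacelike.
\end{lemma}

\begin{proof}
By \cite{BS05}, $M$ has a smooth function $t_0$ with timelike gradient which increases from $-\infty$ to $+\infty$ along every inextendible future-directed causal curve. Lift it to $\tilde M$ and put $t=\int_Kt_0\circ k\,dk$. As $K$ is connected, it preserves the time orientation, so $dt$ is positive on future-directed causal vectors. By monotone convergence, $t$ also increases from $-\infty$ to $+\infty$ along inextendible causal curves. Deck transformations normalize $K$ and preserve its Haar measure, so $t$ descends to $M$.
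\end{proof}

The next lemma is the heart of the proof. The parameter $\epsilon$ serves only to deal with fixed points.

\begin{lemma}\label{lemma:monotone}
Let $K$ act on a manifold $U$ so that the fixed point set has empty interior, and let $g_\tau$, $\tau\in I$, be a smooth family of $K$-invariant Riemannian metrics on $U$. Let $\epsilon\ge0$, and assume that $A\coloneqq(\epsilon^2+a^2)^{1/2}$ is positive on $I\times U$. If
\[
\bar g=-A^{-2}d\tau^2+g_\tau
\]
satisfies \eqref{eq:energy}, then the function $Q\coloneqq A\theta+\nu(A)$ of the slices $\{\tau\}\times U$ satisfies
\[
A\,\nu(Q)\le-\frac12 .
\]
\end{lemma}

\begin{proof}
Let $\nabla$ denote the connection and the gradient of $g_\tau$. Put $\phi=\log A$ and $p=\nu(\phi)$, so that $Q=A(\theta+p)$. The lapse is $e^{-\phi}$, hence $\bar\nabla_\nu\nu=-\nabla\phi$, and the Raychaudhuri equation becomes
\[
\nu(\theta)=-|S|^2-\bric(\nu,\nu)-\dv(\nabla\phi).
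\]
From $\bar\nabla\phi=\nabla\phi-p\nu$ we get $\Box\phi=\dv(\nabla\phi)-\nu(p)-\theta p$. Eliminating $\dv(\nabla\phi)$ gives
\[
\nu(\theta+p)=-|S|^2-\bric(\nu,\nu)-\Box\phi-\theta p,
\]
and therefore
\begin{equation}\label{eq:ray}
A^{-1}\nu(Q)=p^2-|S|^2-\bric(\nu,\nu)-\Box\phi .
\end{equation}

We now compute $\Box\phi$. Each $X\in\kk$ is a Killing field of $\bar g$ tangent to the slices. For $Y$ tangent to a slice we have $\bar g(\bar\nabla_YX,\nu)=-g(SX,Y)$. By the skew-symmetry of $\bar\nabla X$, it follows that
\[
|\bar\nabla X|^2=|\nabla X|^2-2|SX|^2,\qquad \tfrac12\nu(|X|^2)=g(SX,X).
\]
Define an endomorphism of the tangent space of the slice by $W=A^{-2}\sum_\alpha g(X_\alpha,\cdot)X_\alpha$. It is positive semidefinite, and
\[
\tr W=\frac{a^2}{A^2}\le1,\qquad \tr(WS)=p,\qquad \sum_\alpha|SX_\alpha|^2=A^2\tr(WS^2).
\]
We have $\Box\phi=\frac12A^{-2}\Box A^2-2\big(|\nabla\phi|^2-p^2\big)$. Thus \eqref{eq:bochner}, applied to $\bar g$, gives
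\[
A^2\Box\phi=\sum_\alpha|\nabla X_\alpha|^2-2A^2\tr(WS^2)-\sum_\alpha\bric(X_\alpha,X_\alpha)-2|\nabla A|^2+2A^2p^2 .
\]
Substituting this in \eqref{eq:ray}, we arrive at the identity
\begin{equation}\label{eq:identity}
\begin{aligned}
-A\,\nu(Q)={}&A^2\Big(|S|^2-2\tr(WS^2)+(\tr WS)^2\Big)\\
&+\Big(\sum_\alpha|\nabla X_\alpha|^2-2|\nabla A|^2\Big)+\Big(A^2\,\bric(\nu,\nu)-\sum_\alpha\bric(X_\alpha,X_\alpha)\Big).
\end{aligned}
\end{equation}

The third bracket is non-negative by \eqref{eq:energy}, since $a\le A$. Where $a>0$ we have $|\nabla A|\le|\nabla a|$, so the second bracket is at least $\frac12$ by Proposition \ref{prop:bochner}. By continuity and density, it is at least $\frac12$ everywhere.

For the first bracket, take an orthonormal basis in which $S$ is diagonal, and let $w_i\ge0$ be the diagonal entries of $W$ in this basis. The vector $v=(\sqrt{w_1},\dots,\sqrt{w_n})$ has $|v|^2=\tr W\le1$, so $P=\mathrm{Id}-vv^T$ is positive semidefinite. As $S$ is diagonal, $\tr(WS^2)=|Sv|^2$ and $\tr(WS)=v^TSv$. The first bracket is therefore
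\[
|S|^2-2|Sv|^2+(v^TSv)^2=\tr(SPSP)=\big|P^{1/2}SP^{1/2}\big|^2\ge0 .\qedhere
\]
\end{proof}

Integrating Lemma \ref{lemma:monotone} twice bounds the volume of a domain of dependence $D(\Omega)$ in terms of the data on $\Omega$. Compactness of the Cauchy hypersurface is not needed for this.

\begin{proposition}\label{prop:volume}
Let $(M,\bar g)$ be a globally hyperbolic spacetime with a semisimple symmetry, satisfying \eqref{eq:energy}. Let $\Sigma$ be an invariant, smooth, spacelike Cauchy hypersurface. For every compact set $\Omega\subset\Sigma$,
\[
\vol(D(\Omega))\le2\sqrt\pi\int_\Omega a\,\exp\big((a\theta+\nu(a))^2\big)\,d\Sigma,
\]
where the integrand is taken to be $0$ at the zeros of $a$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$, and put $A=(\epsilon^2+a^2)^{1/2}$ and $\hat g=A^2\bar g$. This metric has the same causal structure as $\bar g$, and its lift to $\tilde M$ is $K$-invariant. For $x\in\Sigma$, let $\tau\mapsto E(\tau,x)$ be the future-directed unit speed $\hat g$-geodesic normal to $\Sigma$ at $x$. Let $f(x)$ be its first focal time, or the end of its interval of definition if it has no focal point.

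Every point $y\in D^+(\Omega)\setminus\Sigma$ is joined to $\Sigma$ by a longest $\hat g$-geodesic, which is normal to $\Sigma$ and has no focal point before $y$ \cite[Theorem 14.44]{ONe83}. Its foot point lies in $\Omega$. Focal points are critical values of $E$, so they form a null set. Hence, up to a null set, $D^+(\Omega)$ is contained in the image under $E$ of
\[
\{(\tau,x)\ :\ x\in\Omega,\ 0\le\tau<f(x)\}.
\]

On $\{0\le\tau<f(x)\}$ the map $E$ is a local diffeomorphism, and the Gauss lemma gives
\[
E^*\bar g=-A^{-2}d\tau^2+g_\tau .
\]
The lift of $E$ to the preimage $\tilde\Sigma\subset\tilde M$ is $K$-equivariant, so the lifted metrics $g_\tau$ are $K$-invariant. The fixed point set of $K$ has empty interior in $\tilde\Sigma$. Indeed, if a Killing field vanishes on an open piece of a spacelike hypersurface, then by skew-symmetry its derivative vanishes there too, and so the field is zero. Thus Lemma \ref{lemma:monotone} applies on $K$-invariant product neighborhoods of all these points.

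Write the volume form of $g_\tau$ as $J\,d\Sigma$, so that $J=1$ on $\Sigma$ and $\nu(\log J)=\theta$. Along each curve $E(\cdot,x)$, introduce the parameter $\sigma$ defined by $d\sigma=A^{-2}d\tau$ and $\sigma(0)=0$. Since $\nu=A\,\partial_\tau$, we have $\frac d{d\sigma}=A\nu$. Consequently
\[
\frac d{d\sigma}\log(AJ)=Q,\qquad\frac{dQ}{d\sigma}\le-\frac12,
\]
and hence
\[
AJ\le A(x)\exp\Big(Q(x)\sigma-\frac{\sigma^2}4\Big).
\]
The volume form of $E^*\bar g$ is $A^{-1}J\,d\tau\,d\Sigma$, and along each curve $A^{-1}J\,d\tau=AJ\,d\sigma$. The area formula now gives
\[
\vol(D^+(\Omega))\le\int_\Omega A(x)\int_0^\infty e^{Q(x)\sigma-\sigma^2/4}\,d\sigma\,d\Sigma(x).
\]
Reversing the time orientation changes the sign of $Q$ and gives the corresponding bound for $D^-(\Omega)$. We add the two bounds and use $\int_\RR e^{Q\sigma-\sigma^2/4}d\sigma=2\sqrt\pi\,e^{Q^2}$ to obtain
\[
\vol(D(\Omega))\le2\sqrt\pi\int_\Omega A\,e^{Q^2}d\Sigma .
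\]
Finally, $\nu(A)=A^{-1}\sum_\alpha g(SX_\alpha,X_\alpha)$ satisfies $|\nu(A)|\le|S|\,a$. So the integrand stays uniformly bounded as $\epsilon\to0$, and the claim follows by dominated convergence.
\end{proof}

To pass from volume to lifetime we return to the geodesics of $\bar g$ itself. This step uses no symmetry.

\begin{lemma}\label{lemma:lifetime}
Let $(M,\bar g)$ be a globally hyperbolic spacetime with compact Cauchy hypersurfaces, such that $\bric(\nu,\nu)\ge0$ for all timelike $\nu$. If $M$ has finite volume, then it has finite lifetime.
\end{lemma}

\begin{proof}
Let $t$ be a smooth Cauchy time function with timelike gradient, and put $\Sigma=t^{-1}(0)$. The slab $Z=t^{-1}([-1,0])$ is compact, so the lengths of causal curves in $Z$ are bounded by some $\delta<\infty$. The function $x\mapsto\vol(I^-(x)\cap Z)$ is positive on $\Sigma$, and it is lower semicontinuous by Fatou's lemma. It is therefore bounded below by some $v_0>0$.

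Suppose that a future-directed timelike curve of length $L$ runs from $x\in\Sigma$ to a point $y$. Put $C=I^-(x)\cap Z$. Every point of $C$ is joined to $y$ by a maximizing timelike geodesic, of length at least $L$.

For a past-directed unit vector $u\in T_yM$, let $\gamma_u(s)=\exp_y(su)$. Let $c(u)$ be the supremum of those $s$ for which $\gamma_u|_{[0,s]}$ is maximizing, and let $j_u(s)\,ds\,du$ be the volume element in these polar coordinates. We use two standard facts \cite{BEE96,TG13}. The map $\exp_y$ is injective on $\{su:0<s<c(u)\}$. Moreover, by the curvature assumption, $s^{-n}j_u(s)$ is non-increasing as long as $\gamma_u$ is maximizing.

Let $I_u$ be the set of $s$ such that $\gamma_u(s)\in C$ and $\gamma_u|_{[0,s]}$ is maximizing. Then $I_u\subset[L,\infty)$. Since $\gamma_u$ meets $Z$ in a connected segment, $I_u$ has measure at most $\delta$. For each $s\in I_u$,
\[
\int_0^{c(u)}j_u\ \ge\ j_u(s)\int_0^s\Big(\frac{s'}s\Big)^nds'\ \ge\ \frac L{n+1}\,j_u(s).
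\]
Integrating first over $s\in I_u$ and then over $u$, we obtain
\[
\delta\vol(M)\ \ge\ \frac L{n+1}\int\!\!\int_{I_u}j_u(s)\,ds\,du\ \ge\ \frac L{n+1}\vol(C)\ \ge\ \frac{L\,v_0}{n+1}.
\]
This bounds $L$ independently of the curve. The same argument applies to the past of $\Sigma$. Since every timelike curve extends to one that crosses $\Sigma$ exactly once, the lifetime is finite.
\end{proof}

We can now prove the main result, in a form which allows matter.

\begin{theorem}[Main Theorem]\label{theo:main}
Let $(M,\bar g)$ be a globally hyperbolic spacetime with compact Cauchy hypersurfaces and with a semisimple symmetry, satisfying \eqref{eq:energy}. Then \eqref{eq:volume} holds and $M$ has finite lifetime. In particular, this applies to Einstein flows satisfying hypothesis (1) or (2) of the introduction.
\end{theorem}

\begin{proof}
Lemma \ref{lemma:time} provides an invariant spacelike Cauchy hypersurface $\Sigma$, and $M=D(\Sigma)$. Proposition \ref{prop:volume} with $\Omega=\Sigma$ gives \eqref{eq:volume}, and Lemma \ref{lemma:lifetime} then bounds the lifetime.

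Under hypothesis (1), take $\tilde M=M$ and let $K$ be the commutator subgroup of the given group. Under hypothesis (2), let $\tilde M$ be the universal cover, and let $\kk$ be the sum of all compact semisimple ideals of the Lie algebra of its isometry group. This is a non-zero compact semisimple ideal, preserved by all automorphisms. The corresponding connected subgroup $K$ is compact by Weyl's theorem, and it is normalized by the deck transformations.
\end{proof}

\subsection{Homogeneous Einstein flows}

Let $G/H$ be an almost-effective homogeneous space of dimension $n$ which admits invariant Riemannian metrics. It need not be compact. A \textit{homogeneous Einstein flow} on $G/H$ is a solution $\bar g=-dt^2+g(t)$ of \eqref{eq:vacuum} in which every $g(t)$ is $G$-invariant. Writing $\Ric$ for the Ricci endomorphism, the equation is equivalent to the system
\begin{equation}\label{eq:ode}
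g'=2g(S\cdot,\cdot),\qquad S'=-\theta S-\Ric(g),
\end{equation}
together with the constraints that $S$ is divergence-free and $\scal(g)=|S|^2-\theta^2$. The constraints are preserved by \eqref{eq:ode}. We always take the maximal interval of existence $(T_-,T_+)\ni0$, so that the lifetime is $T_+-T_-$. If $V(t)$ is the volume density of $g(t)$ relative to $g(0)$, then
\begin{equation}\label{eq:theta}
(\log V)'=\theta,\qquad\theta'=-|S|^2\le-\frac{\theta^2}n .
\end{equation}

We need a continuation criterion. For results of this kind in dimension $3+1$, see \cite{Ren95}.

\begin{lemma}\label{lemma:continuation}
If $T_+<\infty$, then $V(t)\to0$ and $\theta(t)\to-\infty$ as $t\to T_+$.
\end{lemma}

\begin{proof}
Since $\theta$ is monotone, the second claim follows from the first. Suppose that the first fails. Then $\int_0^{T_+}|\theta|<\infty$, and by monotonicity $(T_+-t)\theta(t)\to0$. Put $t_j=T_+-2^{-j}$. By \eqref{eq:theta} and the Cauchy--Schwarz inequality,
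\[
\int_{t_j}^{t_{j+1}}|S|\le\Big(2^{-j-1}\big(\theta(t_j)-\theta(t_{j+1})\big)\Big)^{1/2}\longrightarrow0 .
\]
Therefore $\Lambda(t)\coloneqq\exp\big(2\int_0^t|S|\big)$ grows more slowly than any negative power of $T_+-t$.

We have $\Lambda^{-1}g(0)\le g(t)\le\Lambda g(0)$, so the Ricci formula for homogeneous spaces gives $|\Ric(g(t))|\le\mathrm{const}\cdot\Lambda^3$. This is integrable on $[0,T_+)$. By \eqref{eq:ode}, $|S|'\le|\theta||S|+|\Ric|$ almost everywhere, and Gronwall's inequality shows that $|S|$ is bounded. Hence $(g,S)$ stays in a compact subset of the phase space, which contradicts the maximality of $T_+$.
\end{proof}

\begin{theorem}\label{theo:homogeneous}
Assume that $G$ has a non-trivial compact, connected, semisimple normal subgroup $K$. Then every homogeneous Einstein flow on $G/H$ has finite lifetime. Its mean curvature decreases strictly from $+\infty$ to $-\infty$, so exactly one of its slices is maximal, and $V(t)\to0$ as $t\to T_\pm$.
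\end{theorem}

\begin{proof}
Since $K$ is normal, $a$ is $G$-invariant and so depends only on $t$. It is positive because the action is almost effective. With $d\tau=a\,dt$ the metric takes the form required in Lemma \ref{lemma:monotone}, with $\epsilon=0$. Hence $Q=a\theta+a'$ satisfies
\begin{equation}\label{eq:Qode}
Q'\le-\frac1{2a}.
\end{equation}

Suppose that $T_+=\infty$. By \eqref{eq:theta}, a negative value of $\theta$ would force $\theta$ to blow up in finite time, so $\theta\ge0$. Then $a'\le Q\le Q(0)$ for $t\ge0$, and $a$ grows at most linearly. Thus $\int_0^\infty dt/a=\infty$, and \eqref{eq:Qode} gives $Q\to-\infty$. But $a'\le Q$ then contradicts $a>0$. So $T_+<\infty$, and by time reversal $T_->-\infty$.

Lemma \ref{lemma:continuation} gives the limits of $V$ and $\theta$ at both ends. If $\theta$ were constant on an interval, then $S$, and hence $Q$, would vanish on it. This is excluded by \eqref{eq:Qode}.
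\end{proof}

\subsection{The Alekseevskii problem for the Einstein flow}

For the Ricci flow, homogeneous spaces covered by $\RR^n$ carry only immortal solutions \cite{Laf15}. The same holds for the Einstein flow, and in two cases Theorem \ref{theo:homogeneous} provides the converse.

\begin{corollary}\label{cor:alek}
Let $G$ be connected, and assume that $G$ is compact or that $n\le4$. Then a homogeneous Einstein flow on $G/H$ is immortal if and only if the universal cover of $G/H$ is diffeomorphic to $\RR^n$.
\end{corollary}

\begin{proof}
If the universal cover is diffeomorphic to $\RR^n$, then all invariant metrics have $\scal\le0$ by B\'erard-Bergery \cite{BB78}. The constraint gives $|S|^2\le\theta^2$, so $|\theta'|\le\theta^2$, and $\theta$ does not change sign. After reversing time if necessary, $\theta\ge0$, and Lemma \ref{lemma:continuation} gives $T_+=\infty$.

Conversely, assume that the flow is immortal. If $G$ is compact, then its commutator subgroup is trivial by Theorem \ref{theo:homogeneous}. Hence $G/H$ is a torus.

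Now let $n\le4$. We pass to the universal cover and replace $G$ by the identity component of the group of isometries of $g(0)$ that preserve $S(0)$. By uniqueness for \eqref{eq:ode}, this changes neither the solution nor its interval of existence. The isotropy group $H$ is now compact. If $L\supset H$ is a maximal compact subgroup of $G$, then $G/H$ is diffeomorphic to $L/H\times\RR^m$, where $m=\dim G/L$ \cite[Theorem 14.3.11]{HN11}.

Suppose that $L/H$ is not a point. Being closed and simply connected, it has dimension at least $2$, and $L$ is not abelian. Hence $m\le2$, and the commutator algebra $\kk=[\lll,\lll]$ of the Lie algebra $\lll$ of $L$ is non-zero. An $\Ad(L)$-invariant complement of $\lll$ in $\gg$ has dimension at most $2$, so the compact semisimple algebra $\kk$ acts trivially on it. Thus $\kk$ is an ideal of $\gg$, contradicting Theorem \ref{theo:homogeneous}.
\end{proof}

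From dimension $n=5$ on there are simply connected, non-contractible homogeneous spaces whose transitive group has no compact semisimple normal subgroup, such as $\mathrm{SL}(2,\mathbb C)/\mathrm U(1)$; see \cite{Ara23}. For these the function $a$ is unbounded on each slice, and we do not know whether every homogeneous Einstein flow on them recollapses. Applied to the cones $-dt^2+t^2g$, a positive answer for all homogeneous spaces not covered by $\RR^n$ would contain the theorem of B\"ohm and Lafuente \cite{BL23}.

\end{document}
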